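# Critical Yangians, BPS Lie bialgebras and deformed Drinfeld coproducts

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every symmetric quiver with potential, we identify the extended cohomological Hall algebra with the non-negative half of the Yangian of Cao–Okounkov–Zhou–Zhou, and the extended Joyce–Liu vertex coproduct with the deformed Drinfeld coproduct. This generalises a theorem of Jindal–Kaubrys–Latyntsev on tripled ADE quivers. The residue of the vertex coproduct makes the BPS Lie algebra, with a Cartan part added, into a Lie bialgebra. We show that its Drinfeld double is the Lie superalgebra of the Yangian, which proves a conjecture of Cao–Okounkov–Zhou–Zhou.

## 0. Introduction

A symmetric quiver with potential $(Q,W)$ gives rise to two algebras. One is the cohomological Hall algebra (CoHA) $A$ of Kontsevich–Soibelman [KS]. It carries a vertex coproduct $\Delta(z)$, constructed by Jindal, Kaubrys and Latyntsev [JKL] following Joyce [Jo] and Liu [Li]. The other is the Yangian $\mathsf Y$ that Cao, Okounkov, Zhou and Zhou [COZZ2] build from critical stable envelopes, generalising Maulik–Okounkov [MO].

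For tripled ADE quivers, [JKL, §6] identifies the extended CoHA with the Borel half of the Yangian, and its vertex coproduct with Drinfeld's. The authors expect a similar picture in general. They note that their method should reach the spherical subalgebra once an algebra isomorphism is known [JKL, §0.4]. Here we construct the isomorphism and match the coproducts on the whole CoHA, for every symmetric quiver with potential.

Throughout, $T$ is a torus of positive dimension that scales the arrows, possibly trivially, and preserves $W$. We work over $K=\operatorname{Frac}\mathrm H_T(\mathrm{pt},\mathbb C)$, the ground field of $\mathsf Y$. No Künneth, purity or properness hypothesis is made.

### 0.1. The BPS Lie bialgebra

Let $\mathfrak g\subset A$ be the BPS Lie algebra of Davison–Meinhardt [DM]. Let $\mathfrak b=K^{Q_0}\ltimes\mathfrak g$ be its extension by the grading operators.

**Theorem A** (Proposition 2.1.1, Theorem 2.2.1). *For $a\in\mathfrak g$ we have*
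$$\Delta(z)a=a\otimes1+1\otimes a+z^{-1}\delta(a)+O(z^{-2}),\qquad \delta(a)\in\mathfrak g\otimes\mathfrak g.$$
*After an explicit Cartan term is added, $\delta$ makes $\mathfrak b$ a Lie bialgebra.*

### 0.2. The Lie algebra of the Yangian

The matrix coefficients of the classical $r$-matrix span a Lie superalgebra $\mathfrak g_{Q,W}\subset\mathsf Y$. It is conjectured in [COZZ2, §1.3, §4.3] that its positive half is $\mathfrak g$. We prove this and also determine the remaining part.

**Theorem B** (Theorem 4.2.1). *The Lie algebra $\mathfrak g_{Q,W}$ is the Drinfeld double of $\mathfrak b$, and the classical $r$-matrix is its Casimir element. In particular $\mathfrak g^+_{Q,W}\simeq\mathfrak g$.*

### 0.3. Drinfeld's coproduct

The $R$-matrix has a Gauss decomposition
$$R(z)=J_{21}(-z)^{-1}\,\Phi(z)^{-1}\,J(z).$$
In finite type, conjugation by the triangular factor $J(z)$ turns the standard coproduct into the deformed Drinfeld coproduct [GTW]. We take this as the definition of $\Delta_{\rm Dr}(z)$ in general. A priori it is only a family of operators on tensor products of modules.

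Let $\widehat A$ be the extended CoHA of [JKL], with central generators for the framing classes adjoined (§1.4). Let $\mathsf Y^{\ge0}$ be the algebra generated by $\mathfrak g_{Q,W}^+$ and the tautological and framing classes.

**Theorem C** (Theorem 5.3.1). *For every symmetric quiver with potential:*

1. *The CoHA action gives an algebra isomorphism $\widehat A\simeq\mathsf Y^{\ge0}$.*
2. *$\Delta_{\rm Dr}(z)$ is an algebra homomorphism $\mathsf Y\to\mathsf Y\otimes\mathsf Y((z^{-1}))$.*
3. *Its restriction to $\mathsf Y^{\geq0}$ is the extended Joyce–Liu coproduct.*

The factor $\Phi(z)$ turns out to be the Joyce $R$-matrix of the framed quiver, as predicted in [JKL, §0.4].

These results cannot be reduced to spherical elements. For the two-loop quiver with $W=0$ and trivial weights, $A$ is a free supercommutative algebra, up to a sign twist, with generators in every dimension.

### 0.4. Relation to earlier work

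For tripled quivers with the canonical cubic potential, the CoHA was identified with the positive half of the Maulik–Okounkov Yangian by Botta–Davison [BD] and Schiffmann–Vasserot [SV]. See [Zh] for K-theory, and Yang–Zhao [YZ] for an earlier Drinfeld coproduct on CoHAs. The isomorphisms of [BD] and [JKL] hold before inverting the equivariant parameters. We make no claim about such integral forms, or about shifted Yangians.

The idea of comparing the $r$-matrix with the coproduct of a product in a framed CoHA comes from [BD]. Their argument uses the generalised Kac–Moody structure of the preprojective BPS Lie algebra, which we replace by Theorem A. The links between stable envelopes, Hall products and BPS cohomology (Lemma 3.1.2 and the first assertion of Proposition 3.3.1) are known from [Bo, BD, COZZ1]. We include proofs in the form we need.

Taking a residue to obtain a Lie bracket is the Borcherds–Joyce construction. For $W=0$ and no torus, a vertex Lie structure dual to the generators of the CoHA appears in [DoM]. Bounding the coproduct by perverse degree goes back to [DM], and the corresponding degree bounds in the shuffle algebra are due to Jindal–Neguţ [JN].

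## 1. Preliminaries

In this section we fix conventions and recall the structures on the CoHA.

### 1.1. Quivers and signs

**1.1.1.** The finite quiver $Q$ has equally many arrows $i\to j$ and $j\to i$. An arrow $\alpha$ has $T$-weight $t_\alpha$, and no symmetry of the weights is assumed. Write $1_i$ for the basis of $\mathbb N^{Q_0}$, put $|d|=\sum d_i$, and define symmetric forms
$$\chi(d,e)=\sum_i d_ie_i-\sum_{\alpha:i\to j}d_ie_j,\qquad \kappa(d,e)=\sum_{\alpha:i\to j}t_\alpha(d_ie_j+d_je_i).$$

Let $\varphi$ be the vanishing cycle functor of $\operatorname{tr}W$, summed over all critical values and normalised to be the identity for the zero function. If $\mathfrak M_d$ is the stack of $d$-dimensional representations, put
$$A=\bigoplus_d A_d,\qquad A_d=\mathrm H_T(\mathfrak M_d,\varphi\mathbb C)\otimes K.$$
The Künneth formula holds over $K$ by Lemma A.1.

**1.1.2. Signs.** For $a\in A_d$ and $b\in A_e$ of unshifted cohomological degrees $|a|,|b|$, set
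$$\epsilon(a,b)=(-1)^{|a||b|+\chi(d,e)},\qquad \sigma(a\otimes b)=\epsilon(a,b)\,b\otimes a.$$
Commutators, Lie algebras, and tensor products of algebras and operators all follow this rule. The usual sign twist of the product (cf. [JKL, §4.4]) converts it into the super rule with parity $|a|+\chi(d,d)$. We write $a\wedge b=(1-\sigma)(a\otimes b)$ and $\Delta_0a=a\otimes1+1\otimes a$.

### 1.2. Product and vertex coproduct

**1.2.1.** In the Hall product $a\star b$, the class $a$ lives on the subrepresentation. Let $X=(x_{i,n})$ and $Y=(y_{i,m})$ be the Chern roots of representations $E,E'$ of dimensions $d,e$. The Euler class of $-\mathrm{RHom}(E,E')$ is
$$\zeta(X,Y)=\frac{\prod_{\alpha:i\to j}\prod_{n,m}(y_{j,m}-x_{i,n}+t_\alpha)}{\prod_i\prod_{n,m}(y_{i,m}-x_{i,n})}.$$
Let $\tau_z:A\to A[z]$ be pullback along the $\mathrm B\mathbb G_m$-action. Abbreviate $(\tau_z\otimes1)\oplus^*a$ to $a(X+z,Y)$. The **Joyce–Liu coproduct** has components
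$$\Delta_{d,e}(z)a=\frac{a(X+z,Y)}{\zeta(X+z,Y)}\in A_d\otimes A_e((z^{-1})).$$
The Joyce $R$-matrix of [JKL], with its two legs exchanged, is
$$\Phi(z)=(-1)^{\chi(d,e)}\frac{\zeta(Y,X+z)}{\zeta(X+z,Y)}=\prod_{\alpha:i\to j}\frac{\prod(z+x_{j,n}-y_{i,m}+t_\alpha)}{\prod(z+x_{i,n}-y_{j,m}-t_\alpha)}.$$
It equals $1$ if $d=0$ or $e=0$. Since $Q$ is symmetric, the Chern roots cancel to first order:
$$\Phi(z)=1+\kappa(d,e)z^{-1}+O(z^{-2}).\tag{1}$$

**Proposition 1.2.2.** *We have*
$$\Delta(z)=\Phi(z)\,\sigma\,\Delta(-z)\,\tau_z,\tag{2}$$
$$\Delta(z)(a\star b)=(\star\otimes\star)\,\Phi_{23}(z)\,\sigma_{23}\big(\Delta(z)a\otimes\Delta(z)b\big).\tag{3}$$

This is [JKL, §4], where a Künneth hypothesis is imposed. Appendix A gives a proof over $K$.

### 1.3. The BPS Lie algebra

Let $\mathrm{JH}:\mathfrak M_d\to M_d$ be the map to the coarse moduli space. Put $\mathcal A_d=\mathrm{JH}_*\mathbb C[-\chi(d,d)]$, and write ${}^p\tau$ for perverse truncation. For $d\ne0$ we use the following results of [MR] and [DM, Theorems A, C and §4.1].

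- **(P1)** $\mathcal A_d$ lies in perverse degrees $\geq1$. Its truncation ${}^p\tau_{\le1}\mathcal A_d$ is $\mathrm{IC}_{M_d}[-1]$ if a simple representation of dimension $d$ exists, and is zero otherwise. The maps $\oplus:M_d\times M_e\to M_{d+e}$ are finite.
- **(P2)** $A_d=\mathrm H_T(M_d,\varphi\mathcal A_d)\otimes K$, up to shift. The truncations ${}^p\tau_{\le n}\mathcal A_d$ are direct summands, and define an exhaustive filtration by finite-dimensional subspaces $P_nA_d$. Restriction to the noncommutative Hilbert scheme $\mathrm{Hilb}_N(d)$, with $N$ generators at each vertex, is injective on $P_nA_d$ for $N\gg0$.
- **(P3)** The **BPS Lie algebra** $\mathfrak g=\bigoplus_{d\neq0}P_1A_d$ is closed under the commutator. The subspaces $u^k\mathfrak g$, with $u=\sum x_{i,n}$ and $k\geq0$, generate $A$.

For $W=0$ these follow from statements about morphisms of semisimple complexes, which can be tested on perverse cohomology after forgetting $T$. The general case follows by applying $\varphi$ and Lemma A.1. See also [BD] for the equivariant theory.

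### 1.4. The extended CoHA

**1.4.1.** Let $\widehat H$ be the polynomial $K$-algebra on **tautological classes** $p_{i,k}$ ($k\geq0$) and **framing classes** $q_{i,k}$ ($k\geq1$). Let $p_{i,k}$ act on $A$ as multiplication by $\sum_nx_{i,n}^k$, which is a derivation of $\star$. Let $q_{i,k}$ act as zero. Define $\widehat A=A\rtimes\widehat H$ by $[h,a]=h\cdot a$ for each generator $h$. By (P3), $\widehat A$ is generated by $\mathfrak g$ and $\widehat H$.

Put $p_i(s)=\sum p_{i,k}s^k/k!$ and $q_i(s)=\sum q_{i,k}s^k/k!$, and let $\tau_z$ multiply both series by $e^{sz}$. Set
$$C_{ij}(s)=\sum_{\alpha:i\to j}e^{st_\alpha}-\sum_{\alpha:j\to i}e^{-st_\alpha},\qquad U_i(s)=\sum_jC_{ij}(s)p_j(s)+q_i(s).$$
For a series $\Theta=\sum_{k\ge1}\Theta_ks^k$, let
$$\mathbf c_z(\Theta)=\exp\sum_{k\geq1}(-1)^{k-1}(k-1)!\,\Theta_kz^{-k}.$$
This is the total Chern class with Chern character $\Theta$. Define
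$$\widehat\Phi(z)=\mathbf c_z\Big(\sum_iU_i(s)\otimes p_i(-s)\Big)=\sum\widehat\Phi'\otimes\widehat\Phi''.$$
It specialises to $\Phi(z)$ at $q=0$.

Write $\Delta(z)a=\sum a'\otimes a''$. The **extended Joyce–Liu coproduct** is given on $a\in A$ and on generators $h$ of $\widehat H$ by
$$\Delta^{\rm ext}(z)a=\sum a'\widehat\Phi'\otimes(\widehat\Phi''\cdot a''),\qquad \Delta^{\rm ext}(z)h=\tau_zh\otimes1+1\otimes h.\tag{4}$$
It is extended multiplicatively to monomials $ah_1\cdots h_n$. Setting $q=0$ gives the extended CoHA $A^{\rm ext}$ of [JKL, §5] and its coproduct.

**1.4.2. Remark.** If $\kappa$ is nondegenerate, the framing classes split off. Indeed, $C(s)=s\kappa+O(s^2)$, so $C(s)^{-1}q(s)$ is a power series. The substitution $p\mapsto p+C^{-1}q$ commutes with $\tau_z$ and sends $Cp$ to $U$. It therefore embeds $A^{\rm ext}$ in $\widehat A$ compatibly with (4). This applies to tripled ADE quivers, where $\kappa$ is a nonzero multiple of the Cartan matrix.

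## 2. The BPS Lie bialgebra

In this section we prove Theorem A. We will later apply it to framed quivers as well as to $Q$.

### 2.1. The residue of the vertex coproduct

**Proposition 2.1.1.** *For $a\in\mathfrak g$ we have $\tau_za=a$ and*
$$\Delta(z)a=\Delta_0a+z^{-1}\delta(a)+O(z^{-2}),\qquad\delta(a)\in\mathfrak g\otimes\mathfrak g.$$

*Proof.* The coefficient of $z^k$ in $\tau_z$ is obtained by applying $\mathrm H_T(\varphi\,-)$ to a morphism $\mathcal A_d\to\mathcal A_d[-2k]$. For $k>0$ the target lies in perverse degrees $\geq3$, so the morphism vanishes on ${}^p\tau_{\leq1}\mathcal A_d$. Hence $\tau_za=a$, and the components of $\Delta(z)a$ with a factor of dimension zero sum to $\Delta_0a$.

Now let $d,e\neq0$ and $\mathfrak g_{d+e}\neq0$. Put $\mathcal B=\oplus_*(\mathcal A_d\boxtimes\mathcal A_e)$. By (P1), $\mathcal B$ lies in perverse degrees $\geq2$ and
$${}^p\tau_{\leq2}\mathcal B=\oplus_*({}^p\tau_{\leq1}\mathcal A_d\boxtimes{}^p\tau_{\leq1}\mathcal A_e).$$
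Its support contains no simple representation.

Pullbacks and cup products are induced by morphisms of complexes, and $\zeta^{-1}$ has degree $2\chi(d,e)$. So the coefficient of $z^{-k}$ in $\Delta_{d,e}(z)|_{\mathfrak g}$ is induced by a morphism
$$\mathrm{IC}_{M_{d+e}}[-1]\longrightarrow\mathcal B[2k].$$
Only finitely many powers of $z$ in the pullback contribute to it, because $\mathcal B$ is bounded below.

For $k\le0$ this morphism vanishes by perverse degree. For $k=1$, compose it with the map to $({}^p\tau_{\geq3}\mathcal B)[2]$, which lies in perverse degrees $\geq1$. The composite is determined by a map $\mathrm{IC}_{M_{d+e}}\to{}^p\mathcal H^3\mathcal B$. That map is zero, since its source is simple with full support and its target has smaller support. The morphism thus factors through $({}^p\tau_{\leq2}\mathcal B)[2]$. Applying $\varphi$, Thom–Sebastiani and Künneth gives $\delta_{d,e}(a)\in\mathfrak g_d\otimes\mathfrak g_e$. ∎

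### 2.2. The bialgebra axioms

Let $\mathfrak a$ be the span of the $p_{i,0}$, so that $\mathfrak b=\mathfrak a\ltimes\mathfrak g$. Put $k_d=\sum_i\kappa(d,1_i)p_{i,0}$.

**Theorem 2.2.1.** *We have $\sigma\delta=-\delta$ and, for $a\in\mathfrak g_d$ and $b\in\mathfrak g_e$,*
$$\delta[a,b]=[\Delta_0a,\delta b]+[\delta a,\Delta_0b]-\kappa(d,e)\,a\wedge b,\tag{5}$$
$$(\delta\otimes1)\delta=(1-\sigma_{12})(1\otimes\delta)\delta.\tag{6}$$
*Consequently $\delta_{\mathfrak b}(a)=\delta(a)+\frac12k_d\wedge a$ and $\delta_{\mathfrak b}(\mathfrak a)=0$ define a Lie bialgebra structure on $\mathfrak b$.*

*Proof.* Antisymmetry is the coefficient of $z^{-1}$ in (2).

**Cocycle identity.** By (1), (3) and Proposition 2.1.1,
$$\Delta(z)(a\star b)=\Delta_0a\,\Delta_0b+z^{-1}\big(\Delta_0a\,\delta b+\delta a\,\Delta_0b+\kappa(d,e)\,\sigma(a\otimes b)\big)+O(z^{-2}).$$
Subtracting $\epsilon(a,b)$ times the same formula for $b\star a$ gives (5).

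**Co-Jacobi identity.** Split the dimension of $a$ into three nonzero parts. With $z_{13}=z_{12}+z_{23}$, put
$$F=\frac{a(X+z_{13},Y+z_{23},Z)}{\zeta(X+z_{12},Y)\,\zeta(X+z_{13},Z)\,\zeta(Y+z_{23},Z)}.$$
Expand each factor $\zeta^{-1}$ at infinity in its own variable. Then $F=\sum_{k\leq k_0}F_k$, where $F_k$ is a homogeneous rational function of degree $k$ with poles only on the three lines $z_{ij}=0$. By the definitions of $\Delta$ and $\Phi$:

- the Laurent expansion of $F$ along $z_{12}=0$ is $(\Delta(z_{12})\otimes1)\Delta(z_{23})a$;
- that of $F$ along $z_{23}=0$ is $(1\otimes\Delta(z_{23}))\Delta(z_{13})a$;
- that of $\Phi_{12}(z_{12})^{-1}F$ along $z_{13}=0$ is $\sigma_{12}(1\otimes\Delta(z_{13}))\Delta(z_{23})a$.

In each case the variable of the coproduct applied first occurs only in negative powers, by Proposition 2.1.1. The top nonzero component $F_k$ is also the top component of $\Phi_{12}^{-1}F$. It therefore has order at least $k+1$ along each of the three lines. This forces $k\geq3(k+1)$, so $k\leq-2$.

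It follows that $F_{-2}$ has at most simple poles, and we can write
$$F_{-2}=\frac{\lambda}{z_{12}z_{23}}+\frac{\mu}{z_{13}z_{23}}.$$
Taking residues along the three lines gives
$$(\delta\otimes1)\delta a=\lambda,\qquad(1\otimes\delta)\delta a=\lambda+\mu,\qquad\sigma_{12}(1\otimes\delta)\delta a=\mu.$$
This proves (6).

**Cartan term.** The map $\delta_1(a)=k_d\wedge a$ satisfies
$$\delta_1[a,b]=[\Delta_0a,\delta_1b]+[\delta_1a,\Delta_0b]+2\kappa(d,e)\,a\wedge b.$$
Since $\delta_{\mathfrak b}$ also preserves the grading, it is a cocycle by (5). Its dual is the bracket of the semidirect product $\mathfrak a^*\ltimes\mathfrak g^*$, in which $\phi\in\mathfrak a^*$ acts on $\mathfrak g_d^*$ by $-\frac12\phi(k_d)$. Hence it satisfies co-Jacobi. ∎

## 3. Stable envelopes from the vertex coproduct

In this section we recall the Yangian and express its $R$-matrix through $\Delta(z)$.

### 3.1. Framings

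**3.1.1.** A **framing** $c$ consists of:

- a symmetric quiver $Q_c$, obtained by adding to $Q$ a vertex $\infty$ and arrows between $\infty$ and $Q_0$;
- a potential $W_c$ restricting to $W$;
- an extension of the weights to a torus $T_c=T\times T'$ preserving $W_c$, where $T'$ acts trivially on $Q$.

The framing is **auxiliary** if $T_c=T$. We extend scalars to the fraction field of the larger torus without comment, and write $\infty$ also for the dimension vector $1_\infty$.

A representation of dimension $w+\infty$ is stable if it is generated at $\infty$. The stable representations have a smooth moduli space $M_c(w)$. Put
$$V_c=\bigoplus_wV_c(w),\qquad V_c(w)=\mathrm H_{T_c}(M_c(w),\varphi\mathbb C)\otimes\operatorname{Frac}\mathrm H_{T_c}(\mathrm{pt}).$$
Each $V_c(w)$ is finite-dimensional, and $V_c(0)$ is spanned by the vacuum $|c\rangle$.

Let $A^c$ and $\mathfrak g^c$ be the CoHA and BPS Lie algebra of $(Q_c,W_c)$. Let $\mathrm{res}:A^c_{w+\infty}\to V_c(w)$ be restriction to the stable locus, with the line at $\infty$ trivialised.

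**Lemma 3.1.2.** *The map $\mathrm{res}:\mathfrak g^c_{w+\infty}\to V_c(w)$ is an isomorphism.*

*Proof.* If $M_c(w)$ is empty, there is no simple representation and both sides vanish. Otherwise a generic representation is generated at $\infty$. By symmetry so is its dual, and hence it is simple.

The projective map $\pi$ from $M_c(w)$ to the coarse moduli space is an isomorphism over the simple locus. It is small by [COZZ2, §1.5] and [COZZ3], so $\pi_*\mathbb C[\dim M_c(w)]=\mathrm{IC}$. Thus $\mathrm{res}$ is induced by an endomorphism of $\mathrm{IC}[-1]$. This is invertible over the simple locus, hence invertible. ∎

**3.1.3.** We identify $V_c(w)$ with $\mathfrak g^c_{w+\infty}$ from now on. The quotient of a stable representation by an unframed subrepresentation is stable, so the Hall correspondence defines an action of $A$ on $V_c$. A stable representation has no proper subrepresentation that is nonzero at $\infty$. For $a\in A_d$ with $d\neq0$, we obtain
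$$a\cdot\mathrm{res}(\eta)=\mathrm{res}(a\star\eta),\qquad\mathrm{res}(\eta\star a)=0.\tag{7}$$
In particular, $\mathfrak g$ acts on $V_c\subset\mathfrak g^c$ by the bracket.

Let $p_{i,k}$ act by cup product, and let $q_i(s)$ act by the scalar series $C_{i\infty}(s)$ of $Q_c$. This defines a homomorphism
$$\rho:\widehat A\to\prod_c\operatorname{End}V_c.$$

### 3.2. The Yangian

**3.2.1.** Given framings $c_1,c_2$, let $Q_{12}$ be the quiver with both framing vertices and with potential $W_{c_1}+W_{c_2}-W$. Merging the two vertices gives a framing $c_1\oplus c_2$. Its torus has an extra factor $\mathbb G_m$, under which the first framing line has weight $z$.

The fixed components of this $\mathbb G_m$ are $F=M_{c_1}(w_1)\times M_{c_2}(w_2)$. Choose the chamber in which $E_1\oplus E_2$ attracts the extensions with subobject $E_1$. The normal bundle to the attracting set then has Euler class $\zeta(X+z,Y)$, formed for $Q_{12}$. If $\iota$ is the inclusion of the fixed locus, localisation gives an isomorphism
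$$\mathrm{Res}=\zeta(X+z,Y)^{-1}\iota^*:V_{c_1\oplus c_2}\xrightarrow{\ \sim\ }V_{c_1}\otimes V_{c_2}(z).$$
For $\eta$ in the CoHA of $Q_{12}$, of dimension $w+\infty_1+\infty_2$, the definition of $\Delta(z)$ reads
$$\mathrm{Res}(\mathrm{res}\,\eta)=(\mathrm{res}\otimes\mathrm{res})\,\Delta(z)\eta.\tag{8}$$
On the right we keep the terms with $\infty_1$ in the first factor and $\infty_2$ in the second.

**3.2.2.** Write $F'\preceq F$ for the order generated by the relation "$F'$ meets the closure of the attracting set of $F$". The **stable envelope** of a class $\gamma$ on $F$ is the unique class $S(\gamma)$, polynomial in $z$, such that:

- **(S1)** it is supported on the union of the attracting sets of all $F'\preceq F$;
- **(S2)** $\mathrm{Res}\,S(\gamma)$ equals $\gamma$ on $F$, and is $O(z^{-1})$ on the other components.

Existence and uniqueness are stated in [COZZ1, §1.4]. Let $S'$ be the stable envelope for the opposite chamber, with source $V_{c_2}\otimes V_{c_1}$. Put
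$$R(z)=(S'\sigma)^{-1}S=1-z^{-1}\mathbf r+O(z^{-2}),\qquad J(z)=\mathrm{Res}\circ S.$$

Taking matrix coefficients in the first factor, with $c_1$ auxiliary, produces elements of $\prod_c\operatorname{End}V_c$. The **Yangian** $\mathsf Y$ is the $K$-algebra generated by the matrix coefficients of $R(z)$, expanded in $z^{-1}$. The space $\mathfrak g_{Q,W}$ is the span of the matrix coefficients of $\mathbf r$. This is the construction of [COZZ2], with all auxiliary data allowed and signs arranged as in §1.1.2.

**3.2.3.** The standard and Drinfeld coproducts of $y\in\mathsf Y$ are the families of operators
$$\Delta_{\rm st}(z)y=S^{-1}yS,\qquad\Delta_{\rm Dr}(z)y=J(z)\big(\Delta_{\rm st}(z)y\big)J(z)^{-1}=\mathrm{Res}\circ y\circ\mathrm{Res}^{-1}.$$

The triangle lemma [COZZ1, §1.6] says that stable envelopes may be computed in stages. It implies that both $S$ and $S'\sigma$ identify the $R$-matrix of $(c_0,c_1\oplus c_2)$ with a product of those of $(c_0,c_1)$ and $(c_0,c_2)$. To first order, $\mathbf r$ becomes $\mathbf r_{01}+\mathbf r_{02}$. Hence
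$$S^{-1}yS=(S'\sigma)^{-1}y\,(S'\sigma)=\Delta_0y\qquad\text{for }y\in\mathfrak g_{Q,W}.\tag{9}$$

### 3.3. Gauss decomposition

**Proposition 3.3.1.** *We have $S(v_1\otimes v_2)=\mathrm{res}(v_1\star v_2)$ and*
$$J(z)(v_1\otimes v_2)=\sum\mathrm{res}(v_1')\otimes v_1''\cdot v_2,\tag{10}$$
*where $\sum v_1'\otimes v_1''$ is the part of $\Delta(z)v_1$ with $\infty_1$ in the first factor. Moreover,*
$$R(z)=J_{21}(-z)^{-1}\,\Phi(z)^{-1}\,J(z),\tag{11}$$
*where $J_{21}=\sigma J\sigma$ and $\Phi$ is formed for $Q_{12}$.*

*Proof.* Compute $\mathrm{Res}(\mathrm{res}(v_1\star v_2))$ using (8) and (3). In each term, the first tensor factor is the restriction of a product of a framed class with an unframed class coming from $v_2$, in that order. By (7), it vanishes unless the unframed class has dimension zero. The remaining terms give the right side of (10). Condition (S2) now follows from Proposition 2.1.1.

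The class $\mathrm{res}(v_1\star v_2)$ is pushed forward from the variety of stable representations equipped with a subrepresentation $U$ of dimension $w_1+\infty_1$. This variety is irreducible, being a quotient of an open subset of a vector bundle over a product of Grassmannians. The locus where $U$ is stable is open and nonempty, and maps into the attracting set of $F$. So the class is supported on the closure of that set, which gives (S1). Uniqueness proves the first two assertions.

The opposite chamber has Euler class $\zeta(Y,X+z)$. By the definition of $\Phi$,
$$\mathrm{Res}\circ S'\sigma=\Phi(z)J_{21}(-z),\tag{12}$$
and (11) follows. ∎

By (10), $J=\sum_{d\geq0}J_d$ with $J_0=1$, where $J_d$ lowers the first dimension vector by $d$ and raises the second by $d$.

### 3.4. A supply of framings

Fix a nonzero weight $t$ of $T$. Let $c_i$ be the auxiliary framing with potential $W$, one arrow $\infty\to i$ of weight $0$, and one arrow $i\to\infty$ of weight $t$. For this framing, $\kappa(d,\infty)=td_i$.

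**Lemma 3.4.1.**

1. *For each finite-dimensional subspace of $A_d$, there is an auxiliary $c$ such that $a\mapsto a\cdot|c\rangle$ is injective on it.*
2. *For each $i$, there is an auxiliary $c_i'$, with framing arrows only at $i$, such that $V_{c_i'}(1_i)\neq0$.*
3. *The map $\rho$ is injective on $\widehat H$.*

*Proof.* (1) Take potential $W$, and at each vertex take $N$ arrows from $\infty$ of weight $0$ and $N$ arrows to $\infty$ of weight $nt$. Then $M_c(d)$ is a vector bundle over $\mathrm{Hilb}_N(d)$, and the Hall correspondence is its zero section. Therefore
$$a\cdot|c\rangle=a|_{\mathrm{Hilb}_N(d)}\prod_{i,m}(nt-x_{i,m})^N.$$
Choose $N$ using (P2). The last factor acts on a finite-dimensional space, and is a polynomial in $n$ with invertible leading coefficient. It is invertible for all but finitely many integers $n$.

(2) Let $\ell_1,\dots,\ell_m$ be the loops at $i$. Take arrows $\alpha_1,\dots,\alpha_n:\infty\to i$ and $\beta_1,\dots,\beta_n:i\to\infty$, with $n>m$. Use the potential $W+\sum_{k\leq m}\beta_k\ell_k\alpha_1$, and choose weights making it invariant.

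The superdimension of $V_c(1_i)$ for the cohomological parity is the Euler characteristic of the non-equivariant critical cohomology. We compute this on the fixed locus of the $\mathbb G_m$ scaling $\alpha_2,\dots,\alpha_n$, which has two parts.

- The first is $\mathbb A^{m+n}$ with function $\operatorname{tr}W(\ell)+\sum\beta_k\ell_k$. Translating the $\beta_k$ makes the function quadratic up to a constant, so this part contributes $1$.
- The second is $\mathbb A^m\times\mathbb P^{n-2}$ with function $\operatorname{tr}W(\ell)$. It contributes $(n-1)e_0$, with $e_0$ independent of $n$.

The sum is nonzero for large $n$.

(3) Take a sum of copies of the $c_i'$ and the $c_i$, with independent spectral parameters $z'_{i,l}$ and $z_{i,l}$. After extending $K$, choose an eigenvector of $x_{i,1}$ in $V_{c'_i}(1_i)$, with eigenvalue $\lambda_i$. Using localisation, consider the tensor product of these eigenvectors with the vacua $|c_i\rangle$. On this vector,
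$$p_i(s)=\sum_le^{s(z'_{i,l}+\lambda_i)},\qquad q_i(s)=(e^{st}-1)\sum_le^{sz_{i,l}}+g_i(s)p_i(s),$$
for fixed scalar series $g_i$ with $g_i(0)=0$. After an invertible linear change, the generators of $\widehat H$ thus act as the power sums of degrees $\geq0$ in independent alphabets. No nonzero polynomial in these vanishes for alphabets of all sizes. ∎

## 4. The Lie algebra of the Yangian is a Drinfeld double

In this section we read off the classical $r$-matrix from (11) and prove Theorem B.

### 4.1. Lowering operators

The Drinfeld double is $\mathfrak b\oplus\mathfrak b^*$, where the dual is graded. Writing $\delta_{\mathfrak b}b=\sum b'\otimes b''$, its remaining brackets are
$$[f,g](b)=\sum g(b')f(b''),\qquad[f,b]=f\circ\mathrm{ad}_b+(f\otimes1)\delta_{\mathfrak b}b.$$

The cobracket of $\mathfrak g^c$ has a component $\delta_c:V_c\to\mathfrak g\otimes V_c$. For $f\in\mathfrak g^*$, and for $d\in\mathbb Z^{Q_0}\subset\mathfrak a^*$, define
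$$\rho(f)=(f\otimes1)\delta_c,\qquad\rho(d)=\rho\Big(\tfrac12k_d+\sum_id_iq_{i,1}\Big).$$
The operator $h_d=\rho(d)+\frac12\rho(k_d)$ acts on $V_c(w)$ by $\kappa(d,w+\infty)$.

**Proposition 4.1.1.** *This extends $\rho|_{\mathfrak b}$ to a faithful representation of the double on the family $(V_c)$.*

*Proof.* Apply (5) in $\mathfrak g^c$ to $a\in\mathfrak g_d$ and $v\in V_c$. Take the component in $\mathfrak g\otimes V_c$ and apply $f\otimes1$, with $f\in\mathfrak g^*$. The result is
$$[\rho(f),\rho(a)]=\rho(f\circ\mathrm{ad}_a|_{\mathfrak g})+\rho\big((f\otimes1)\delta a\big)-f(a)h_d.$$
This is the relation of the double, because the components of $[f,a]$ in $\mathfrak a^*$ and $\mathfrak a$ are $-f(a)d$ and $-\frac12f(a)k_d$.

The component of (6) in $\mathfrak g\otimes\mathfrak g\otimes V_c$ gives $[\rho(f),\rho(g)]=\rho[f,g]$ for $f,g\in\mathfrak g^*$. The relations involving $\mathfrak a\oplus\mathfrak a^*$ follow from the grading.

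For $a\in\mathfrak g_d$ and $f\in\mathfrak g_d^*$, the displayed relation gives
$$\rho(f)\rho(a)|c_i\rangle=-td_i\,f(a)\,|c_i\rangle.\tag{13}$$
Choosing $i$ with $d_i\neq0$ shows that $\rho$ is injective on $\mathfrak g_d$ and $\mathfrak g_d^*$. Injectivity on $\mathfrak a\oplus\mathfrak a^*$ follows from Lemma 3.4.1(3). ∎

### 4.2. The classical $r$-matrix

Choose dual homogeneous bases $e_k,e^k$ of $\mathfrak g_d,\mathfrak g_d^*$. Put $\Omega^d=\sum_k\rho(e_k)\otimes\rho(e^k)$ and $\Omega=\sum_d\Omega^d$.

**Theorem 4.2.1.** *On $V_{c_1}(w_1)\otimes V_{c_2}(w_2)$ we have*
$$\mathbf r=\Omega+\Omega_{21}+\kappa(w_1+\infty_1,w_2+\infty_2),\tag{14}$$
*which is the action of the Casimir element of the double. The map $\rho$ is an isomorphism $\mathfrak b\oplus\mathfrak b^*\to\mathfrak g_{Q,W}$.*

*Proof.* By antisymmetry, the component $V_c\to V_c\otimes\mathfrak g$ of the cobracket is $-\sigma\delta_c$. So (10) and Proposition 2.1.1 give
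$$J(z)=1-z^{-1}\Omega_{21}+O(z^{-2}).\tag{15}$$
Substituting (15) and (1) into (11) proves (14). The last term of (14) equals
$$\sum_i\big(\rho(p_{i,0})\otimes\rho(1_i)+\rho(1_i)\otimes\rho(p_{i,0})\big).$$
Hence $\mathbf r$ is the Casimir element, and all its matrix coefficients lie in the image of the double.

For the converse, take $c_1=c_i$ with $d_i\neq0$, and let $a\in\mathfrak g_d$ be homogeneous. By (13), the matrix coefficient of $\mathbf r$ from $a\cdot|c_i\rangle$ to the vacuum is $\pm td_i\,\rho(a)$. Thus $\rho(\mathfrak g)\subset\mathfrak g_{Q,W}$.

The coefficient from the vacuum to a homogeneous covector $\lambda\in V_{c_i}(d)^*$ is $\pm\rho(f)$, where $f(a)=\lambda(a\cdot|c_i\rangle)$. By (13), these $f$ span $\mathfrak g_d^*$.

Finally, the vacuum coefficient for $c_i$ is $t\rho(p_{i,0})$. A diagonal coefficient in $V_{c_i'}(1_i)$ is $\rho(q_{i,1})$ modulo $\rho(\mathfrak a)$. So $\rho$ is surjective, and it is injective by Proposition 4.1.1. ∎

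## 5. Drinfeld's coproduct on the critical Yangian

In this section we pass from Lie algebras to the full algebras and prove Theorem C.

### 5.1. The CoHA action on a sum of framings

**Proposition 5.1.1.** *For every $x\in\widehat A$ we have*
$$\mathrm{Res}\circ\rho(x)\circ\mathrm{Res}^{-1}=(\rho\otimes\rho)\,\Delta^{\rm ext}(z)x.\tag{16}$$
*Moreover, $\rho$ is injective on $\widehat A$.*

*Proof.* On the fixed locus the tautological and framing bundles split, and the first summand is twisted by $z$. This gives (16) for the generators of $\widehat H$.

For $a\in A$, it suffices to evaluate on classes $\mathrm{res}(\eta)$ from $Q_{12}$, which span by Proposition 3.3.1. Equations (7), (8) and (3) give
$$\mathrm{Res}(a\cdot\mathrm{res}\,\eta)=\sum\epsilon(a'',\eta')\;a'\cdot\mathrm{res}(\Phi'\eta')\otimes(\Phi''a'')\cdot\mathrm{res}(\eta'').$$
Here $\Phi=\sum\Phi'\otimes\Phi''$ is formed for $Q_{12}$. Its first leg is framed, with Chern root $0$ at $\infty_1$ after restriction, and its second leg is unframed. It is therefore $\widehat\Phi$ evaluated at $q_i=C_{i\infty_1}$. This is formula (4), so (16) holds for $a$ and hence for all $x$.

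Suppose now that $\rho(\sum_ka_kh_k)=0$, where the $a_k\in A_d$ are linearly independent and $h_k\in\widehat H$. By Lemma 3.4.1(1), choose $c_1$ so that the vectors $a_k\cdot|c_1\rangle$ are independent. Apply (16) to $|c_1\rangle\otimes v$ and project to $V_{c_1}(d)\otimes V_{c_2}$. The result is polynomial in $z$, and at $z=0$ it reads
$$\sum_ka_k\cdot|c_1\rangle\otimes\rho(\theta h_k)v=0.$$
Here $\theta$ is the automorphism of $\widehat H$ that shifts each $q_{i,l}$ by its value on $c_1$. Since $c_2$ and $v$ are arbitrary, Lemma 3.4.1(3) gives $h_k=0$ for all $k$. ∎

### 5.2. The triangular factor

We now suppress $\rho$ from the notation. Put $u=\sum_ip_{i,1}$ and $\nu=\sum_ip_{i,0}$. The following recursion is modelled on [GTW].

**Lemma 5.2.1.** *Write $J_d=\sum_kJ_{d,k}z^{-k}$. For $d\neq0$ we have $J_{d,0}=0$ and*
$$|d|\,J_{d,k+1}=[\Delta_0u,J_{d,k}]-\sum_{0<e\leq d}|e|\,J_{d-e,k}\,\Omega^e_{21}.$$
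*In particular, each $J_{d,k}$ lies in the tensor square of the algebra generated by $\mathfrak g_{Q,W}$ and $u$.*

*Proof.* Put
$$D=\Delta_0u+z\,\nu\otimes1,\qquad D'=D+\sum_e|e|\,\Omega^e_{21}.$$
We have $\mathrm{Res}\circ u=D\circ\mathrm{Res}$ by (16), and $DJ-JD'=O(z^{-1})$ by (15).

For a class $\gamma$ on $F$, consider $\xi=uS(\gamma)-S(D'\gamma)$. If $D'\gamma$ is nonzero on $F'\neq F$, then so is $S(\gamma)$ by (15), and thus $F'\preceq F$. Hence $\xi$ satisfies (S1). Also, $\mathrm{Res}\,\xi=(DJ-JD')\gamma$ vanishes on $F$ and is $O(z^{-1})$ elsewhere.

So $S(\gamma)+\xi$ is again a stable envelope of $\gamma$, and uniqueness gives $\xi=0$. The recursion is the resulting identity $DJ=JD'$, written in components. ∎

**Lemma 5.2.2** (cf. [COZZ2, §1.3]). *The algebra $\mathsf Y$ contains $\widehat H$, and is generated by $\widehat H$ and $\mathfrak g_{Q,W}$.*

*Proof.* The operator $\Phi(z)$ in (11) is $\mathbf c_z(\Theta)$, where
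$$\Theta=\sum_i\big(U_i(s)\otimes p_i(-s)-p_i(s)\otimes q_i(-s)\big).$$
By triangularity, the vacuum coefficient of $R$ is that of $\Phi^{-1}$. On $|c_i\rangle$ we have $\Theta=(e^{st}-1)p_i(-s)$. Taking logarithms shows that all $p_{i,k}$ lie in $\mathsf Y$.

Lemma 5.2.1 now gives $J_{d,k}\in\mathsf Y\otimes\mathsf Y$. By (11), all matrix coefficients of $\Phi$, and hence of $\Theta$, lie in $\mathsf Y$. On the nonzero space $V_{c_i'}(1_i)$, the second part of $\Theta$ is $-e^{sx_{i,1}}\otimes q_i(-s)$. Thus all $q_{i,k}$ lie in $\mathsf Y$.

Conversely, (11) and Lemma 5.2.1 express every matrix coefficient of $R$ in terms of $\widehat H$ and $\mathfrak g_{Q,W}$. ∎

### 5.3. The comparison theorem

**Theorem 5.3.1.** *The map $\rho:\widehat A\to\mathsf Y^{\geq0}$ is an algebra isomorphism. The operators $\Delta_{\rm Dr}(z)y$ come from a unique algebra homomorphism $\mathsf Y\to\mathsf Y\otimes\mathsf Y((z^{-1}))$, and*
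$$\Delta_{\rm Dr}(z)\circ\rho=(\rho\otimes\rho)\circ\Delta^{\rm ext}(z).$$

*Proof.* The algebra $\widehat A$ is generated by $\mathfrak g$ and $\widehat H$. By Theorem 4.2.1 and Lemma 5.2.2, its image is the subalgebra $\mathsf Y^{\geq0}$ of $\mathsf Y$. Proposition 5.1.1 gives injectivity and the displayed identity.

The algebra $\mathsf Y\otimes\mathsf Y$ acts faithfully on the family of all $V_{c_1}\otimes V_{c_2}$, and conjugation by $\mathrm{Res}$ is multiplicative. By Lemma 5.2.2, it remains to show that $\Delta_{\rm Dr}(z)f$ lies in $\mathsf Y\otimes\mathsf Y((z^{-1}))$ for $f\in\mathfrak g_d^*$.

Equations (9) and (12) give two expressions:
$$\Delta_{\rm Dr}(z)f=J(z)\,(\Delta_0f)\,J(z)^{-1}=\Phi(z)J_{21}(-z)\,(\Delta_0f)\,J_{21}(-z)^{-1}\Phi(z)^{-1}.$$
The first shows that every component has degree in $-\mathbb N^{Q_0}$ in the first factor. The second shows the same for the second factor. The two degrees add up to $-d$, so only finitely many components are nonzero. By the first expression and Lemma 5.2.1, each of them lies in $\mathsf Y\otimes\mathsf Y[[z^{-1}]]$. ∎

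## Appendix A. The vertex bialgebra over $K$

**Lemma A.1.** *The $T$-equivariant Künneth maps used above are isomorphisms over $K$.*

*Proof.* Equivariant cochains on a product are the derived tensor product, over $\mathrm H_T(\mathrm{pt})$, of the cochains on the factors [BL]. The resulting Tor spectral sequence has finitely many columns, because this ring has finite global dimension. Tensoring with $K$ is exact and kills all higher Tor groups. ∎

*Proof of Proposition 1.2.2.* Equation (2) follows from cocommutativity of $\oplus^*$, the identity $\oplus^*\tau_z=(\tau_z\otimes\tau_z)\oplus^*$, and the definition of $\Phi$.

For (3) we use torus localisation, as in [Da, La]. Let $a\in A_{d_1}$, $b\in A_{d_2}$ and $d=d_1+d_2=e_1+e_2$. Let $Z$ parametrise points $E\in\mathrm{Rep}_d$ together with a subrepresentation $U$ of dimension $d_1$. The class $a\star b$ is a pushforward along the proper map $p:Z\to\mathrm{Rep}_d$.

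Work equivariantly for $\mathrm{GL}_{e_1}\times\mathrm{GL}_{e_2}\times T\times\mathbb G_m$, where $\mathbb G_m$ scales $\mathbb C^{e_1}$. Restriction to its fixed locus in $\mathrm{Rep}_d$ is $(\tau_z\otimes1)\oplus^*$. The fixed components of $Z$ are products $Z'\times Z''$ of varieties of the same kind, on which $U=U'\oplus U''$. Let $X_1,X_2,Y_1,Y_2$ be the Chern roots of $U'$, $\mathbb C^{e_1}/U'$, $U''$ and $\mathbb C^{e_2}/U''$.

The virtual normal bundle of $p$ is $-\mathrm{RHom}(U,E/U)$. Taking its moving part, the localisation formula gives
$$(a\star b)(X+z,Y)=\sum(p'\times p'')_*\big[a(X_1+z,Y_1)\,b(X_2+z,Y_2)\,\zeta(X_1+z,Y_2)\,\zeta(Y_1,X_2+z)\big].$$

This formula is valid in critical cohomology with Laurent series coefficients. Indeed, let $j$ be the inclusion of the complement of a fixed locus. Some monic polynomial in $z$ vanishes in the equivariant cohomology of that complement. It therefore acts by zero on $j_*\mathbb C$ and on $\varphi j_*\mathbb C$, while it is invertible as a Laurent series in $z^{-1}$.

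Now divide by $\zeta(X+z,Y)=\prod_{k,l}\zeta(X_k+z,Y_l)$ and use the projection formula. The bracket becomes
$$\big(\Delta(z)a\otimes\Delta(z)b\big)\,\frac{\zeta(Y_1,X_2+z)}{\zeta(X_2+z,Y_1)}.$$
Exchanging the two middle factors gives (3). ∎
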